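\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypotheses}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Diff}{Diff}
\numberwithin{equation}{section}

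\title{Topological Severi inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective $n$-fold, let $a\colon X\to A$ be a generically finite morphism to an abelian variety and let $X\to Y\to A$ be its Stein factorization. Denote by $e_a(X)$ the Euler characteristic of the intersection cohomology of $Y$, multiplied by $(-1)^n$; if $a$ is finite, this is the Chern number $c_n(\Omega^1_X)$.

We prove that $e_a(X)\le 2^{n-1}\vol(K_X)$, and that $e_a(X)\le\vol(K_X)$ if $a$ is birational onto its image. Both bounds are sharp in every dimension. Among varieties of general type of dimension $\ge2$, equality characterizes smooth double covers of abelian varieties and smooth ample divisors, respectively.

The two bounds are special cases of an inequality with coefficients in a local system, which gives
$$\chi(\IC(\V))\le \operatorname{rk}(\V)\cdot\vol(K_X+D)$$
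for every simple perverse sheaf on an abelian variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we show that the canonical volume of a variety of maximal Albanese dimension controls its topology, and we find the optimal constants. For a minimal surface the Severi inequality can be read in two ways, as $K^2\ge4\chi$ or as $c_2\le 2c_1^2$. Its known generalizations to higher dimension start from the first form. We extend the second one, which in dimension $\ge3$ is a different statement and needs a different proof.
\smallskip

The setting is the following. Let $X$ be a smooth complex projective variety of dimension $n$ and let $a\colon X\to A$ be a morphism to an abelian variety, generically finite onto its image. The top Chern number of $X$ changes under blow-ups, so we pass to the Stein factorization $X\to Y\to A$ and set
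$$e_a(X):=(-1)^n\sum_i(-1)^i\dim IH^i(Y,\C).$$
This is a birational invariant of $a$, and it equals $(-1)^nc_n(X)$ if $a$ is finite. By generic vanishing (\cite{KW}, \cite{Sc}) it is also the dimension of $IH^n(Y,\mathbb L)$ for a general rank one local system $\mathbb L$ on $A$. So it is the topological counterpart of the continuous rank $h^0_a(X,K_X)=\chi(\omega_X)$.

We prove (Corollary \ref{cor: severi}) that
\begin{equation}\label{eq: general}
e_a(X)\le 2^{n-1}\vol(K_X),
\end{equation}
and that, if $a$ is birational onto its image,
\begin{equation}\label{eq: birational}
e_a(X)\le \vol(K_X).
\end{equation}
Nothing is assumed about the singularities of $a(X)$ or about the subvarieties contracted by $a$. Both inequalities follow from a single estimate (Theorem \ref{thm: main}), in which the excess of $e_a(X)$ over the volume is bounded by an explicit contribution of each ramification divisor. That estimate is an equality for smooth simple cyclic covers of abelian varieties, in every degree. It allows coefficients in any local system, and therefore bounds the Euler characteristic of every simple perverse sheaf on an abelian variety (Corollary \ref{cor: perverse}).

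In the second part of the paper we classify the extremal varieties (Theorem \ref{thm: equality}). Assume that $X$ is of general type, $n\ge2$ and $a$ is the Albanese map. Then:
\begin{itemize}
\item[(a)] equality holds in \eqref{eq: general} exactly when the canonical model of $X$ is a double cover of $A$ with smooth ample branch divisor;
\item[(b)] equality holds in \eqref{eq: birational} exactly when $a(X)$ is a smooth ample divisor.
\end{itemize}
\smallskip

Let us compare these statements with earlier work. For surfaces, the inequality $K^2\ge 4\chi$ was proven by Manetti \cite{Ma} when $K$ is ample and by Pardini \cite{Pa} in general. Barja \cite{Ba} and Zhang \cite{Zh} extended it to $\vol(K_X)\ge2\,n!\,\chi(\omega_X)$. When the Albanese map is birational onto its image, Barja, Pardini and Stoppino \cite{BPS} obtained the constant $\frac52\,n!$ and asked \cite[Question 7.13]{BPS} whether
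\begin{equation}\label{eq: question}
(n+1)!\,\chi(\omega_X)\le\vol(K_X).
\end{equation}
For surfaces this is Reid's conjecture $c_2\le c_1^2$; after a partial result of Catanese \cite{Ca}, it has just been proven by Du and Ling \cite{DL}. In higher dimension, \eqref{eq: birational} is classical for \emph{smooth} subvarieties of abelian varieties, whose cotangent bundle is nef \cite{DPS}. We do not know of an earlier version of \eqref{eq: general} or of \eqref{eq: birational} for $n\ge3$ without such a positivity assumption.

Our results have two limitations. First, they do not settle \eqref{eq: question} for $n\ge3$. The left-hand sides of \eqref{eq: birational} and \eqref{eq: question} agree for smooth ample divisors, but not in general. Second, on a surface $e_a(X)$ is $c_2(X)$ minus the number of curves contracted by $a$. So for $n=2$ we recover $c_2\le2c_1^2$ and $c_2\le c_1^2$ only when $a$ is finite, and the results of \cite{Pa} and \cite{DL} are stronger.
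\smallskip

The proof uses neither \'etale covers nor induction on the dimension. The intersection cohomology $\cD$-module of $Y$ has $e_a(X)$ global sections that are linearly independent over the translation invariant differential operators. Their derivatives can be written as polynomials in one variable $\tau$, with rational functions on $X$ as coefficients. The leading coefficients are pluricanonical forms, and we count them according to their poles. The main point is a local estimate for these poles (Proposition \ref{prop: local}), which takes the same form along a fold, a cuspidal edge and a contracted divisor.

Viewing global sections as a module over the invariant operators is an idea of Nakayashiki \cite{Na}, and it underlies the Fourier--Mukai transform for $\cD$-modules (see \cite{Sc}). Comparisons between the order of an operator and the order of a pole are familiar from the theory of Hodge ideals \cite{MP}, and they also occur in recent work on Durfee type inequalities \cite{LYZ}.

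The final section contains examples and two questions.

\section{Set-up and preliminaries}\label{sec: prelim}

\subsection{Notation and conventions}
Varieties are complex and irreducible. Following \cite{BPS}, a \emph{generically finite} morphism need not be dominant, and $a\colon X\to A$ is \emph{strongly generating} if $a^*\colon\Pic^0(A)\to\Pic^0(X)$ is injective. In that case no nonzero $1$-form of $A$ pulls back to zero, and $a$ does not factor through a nontrivial connected \'etale cover of $A$. An \emph{immersion} is a morphism of smooth varieties with everywhere injective differential.

\begin{hyp}\label{hyp}
$X$ is a smooth projective variety of dimension $n\ge1$, and $a\colon X\to A$ is a generically finite morphism to an abelian variety of dimension $q$, with Stein factorization $X\to Y\xrightarrow{\nu}A$. Moreover $D$ is a reduced simple normal crossing divisor on $X$, possibly zero, and $\V$ is a local system of rank $\rho$ on $X\setminus D$.
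\end{hyp}

These hypotheses are in force throughout the paper. We fix a vector bundle $\cV$ on $X$ with a flat logarithmic connection whose horizontal sections on $X\setminus D$ form $\V$ \cite{Del}. If $D=0$ and $\V=\C$, then $\cV=\OO_X$.

\begin{defn}
Let $\IC(\V)$ be the perverse sheaf on $Y$ obtained by intermediate extension of $\V[n]$ from a dense open set. We put $e_a(X,\V):=\chi(Y,\IC(\V))$ and $e_a(X):=e_a(X,\C)$.
\end{defn}

A prime divisor $E\subset X$ is \emph{contracted} if $\dim a(E)<n-1$. It is a \emph{ramification divisor} if it is not contracted and the map from $X$ to the normalization of $a(X)$ is ramified along $E$. We set
$$r_E:=\min\{\ord_E(a^*\vartheta)\mid \vartheta\in H^0(A,\Omega^n_A)\}.$$
Thus $r_E\ge1$ if and only if $a$ is not an immersion at the general point of $E$. This holds for contracted divisors and for ramification divisors.

\subsection{Volume and restricted volume}
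We recall from \cite[Theorems A and B]{BFJ} that the volume is of class $C^1$ on the big cone. At a big divisor $B$, its derivative in the direction of a prime divisor $E$ is $n\vol_{X|E}(B)$, where $\vol_{X|E}$ is the restricted volume. In particular $\vol_{X|E}$ is continuous on the big cone. For $B=\sum b_EE$, Euler's identity gives
\begin{equation}\label{eq: euler}
\vol(B)=\sum_E b_E\vol_{X|E}(B).
\end{equation}

\begin{lem}\label{lem: restricted}
Let $B$ be a big divisor and $E$ a prime divisor. For real $x>0$ put
$$h_E(x):=h^0(\cV(\lfloor xB\rfloor))-h^0(\cV(\lfloor xB\rfloor-E)).$$
Then $h_E(x)\le\rho\vol_{X|E}(B)\frac{x^{n-1}}{(n-1)!}+o(x^{n-1})$ as $x\to\infty$.
\end{lem}

\begin{proof}
Fix an ample divisor $H$ and an integer $p>0$, and let $s=\lceil x/p\rceil$. The divisor $spB-\lfloor xB\rfloor$ takes finitely many values, so $\cV^\vee(s(pB+H)-\lfloor xB\rfloor)$ is globally generated for large $x$. Hence there is a map $\cV(\lfloor xB\rfloor)\to\OO_X(s(pB+H))^{\oplus\rho}$ which is an isomorphism at the generic point of $E$. It follows that
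$$\limsup_{x\to\infty}\ (n-1)!\,h_E(x)/x^{n-1}\le\rho\vol_{X|E}(B+\tfrac1pH).$$
Now let $p\to\infty$.
\end{proof}

\subsection{General frames}\label{ssec: frames}
Let $\theta_1,\dots,\theta_q$ be a general basis of $H^0(A,\Omega^1_A)$. We use the following notation:
\begin{itemize}
\item $\theta:=a^*(\theta_1\wedge\dots\wedge\theta_n)\neq0$ and $R:=\dv(\theta)$;
\item $B:=R+D=\sum b_EE$, an effective divisor linearly equivalent to $K_X+D$;
\item $\partial_1,\dots,\partial_n$ are the commuting rational vector fields dual to $a^*\theta_1,\dots,a^*\theta_n$;
\item $\pi$ is the map to $\C^n$ given, near any point of $X$, by primitives of $a^*\theta_1,\dots,a^*\theta_n$.
\end{itemize}
A prime divisor $E$ is \emph{special} if $E\subseteq D$ or $r_E\ge1$. There are finitely many special divisors, and they do not depend on the basis. The remaining components of $B$ are called \emph{polar}.

\begin{lem}\label{lem: frame}
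For a general basis the following hold.
\begin{enumerate}[(i)]
\item If $E$ is special, then $\ord_E\theta=r_E$, and for every $\omega\in H^0(A,\Omega^1_A)$ the functions $\langle a^*\omega,\partial_i\rangle$ have no pole along $E$.
\item If $E$ is polar, then $\ord_E\theta=1$.
\item If a component $E$ of $B$ is not contracted, then $\pi_{|E}$ is an immersion at a general point.
\item If there are no polar divisors, then $a(X)$ is a translate of an abelian subvariety.
\end{enumerate}
\end{lem}

\begin{proof}
Decomposable forms span $H^0(A,\Omega^n_A)$, so a general one has minimal order along each special divisor. Since $\langle a^*\omega,\partial_i\rangle\theta$ is obtained from $\theta$ by replacing $\theta_i$ with $\omega$, we get (i). For the finitely many special divisors (iii) is clear.

For polar divisors we use the standard dimension count for generic projections (cf.\ \cite{Mat}). Let $X^\circ\subseteq X\setminus D$ be the open set where $a$ is an immersion. For $x\in X^\circ$ view $T_x=T_xX$ as a subspace of $\fa=\operatorname{Lie}(A)$. The common kernel $\Pi$ of $\theta_1,\dots,\theta_n$ is a general point of the Grassmannian $\mathbb G$ of subspaces of codimension $n$. If $T_x$ does not depend on $x$, then $a(X)$ is a translate of an abelian subvariety and there are no polar divisors.

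Otherwise the second fundamental form $\mathrm{II}$ is not identically zero. The variety of triples $(x,[v],\Pi)$ with $0\ne v\in T_x\cap\Pi$ is irreducible of dimension $\dim\mathbb G+n-1$. The conditions
$$T_x\cap\Pi=\C v,\qquad \mathrm{II}_x(v,v)\notin(T_x+\Pi)/T_x$$
define a nonempty open subset. So for general $\Pi$ they hold at the general point of every polar divisor. At such a point the Jacobian of $\pi$ has nonzero derivative along $v$, which spans $\ker d\pi$. This gives (ii) and (iii). Finally, the Schubert divisors $\{T\mid T\cap\Pi\neq0\}$ are ample and have no common point. Hence a general one meets the image of the nonconstant map $x\mapsto T_x$, and (iv) follows.
\end{proof}

\begin{lem}\label{lem: fields}
Let $E$ be a prime divisor with local equation $t$, and let $r=\ord_E\theta$. At the generic point of $E$ the fields $t^r\partial_i$ are regular. If $E$ is contracted, they are tangent to $E$.
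\end{lem}

\begin{proof}
The contraction of the local volume form $t^{-r}\theta$ with $t^r\partial_i$ is $\pm a^*(\bigwedge_{l\le n,\,l\neq i}\theta_l)$. This form is regular, and it restricts to zero on $E$ if $\dim a(E)<n-1$.
\end{proof}

Let $E\not\subseteq D$ be a component of $B$ that is not contracted. By Lemma \ref{lem: frame} (iii), at a general point of $E$ there are analytic coordinates $(u,t)$ on $X$ and $(u,w)$ on $\C^n$, with $u=(u_1,\dots,u_{n-1})$, such that
\begin{equation}\label{eq: normal form}
E=\{t=0\},\qquad \pi(u,t)=(u,t^m),\qquad m=b_E+1.
\end{equation}
We fix such a point and such coordinates for every $E$. Let $\omega=\sum_{l>n}c_l\theta_l$ be general (so $\omega=0$ if $q=n$), and let $y$ be a local primitive of $a^*\omega$.

\begin{lem}\label{lem: y}
If $E$ is not a ramification divisor, then $y(u,\zeta t)\not\equiv y(u,t)$ for every $m$-th root of unity $\zeta\ne1$. If $E$ is polar, then $\partial y/\partial t$ does not vanish identically on $E$.
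\end{lem}

\begin{proof}
Locally $a$ is given by $\pi$ together with primitives $y_l$ of the $a^*\theta_l$, $l>n$. If all the $y_l$ are invariant under some $\zeta\neq1$, then so are $a$ and its lift to the normalization of $a(X)$. Hence $E$ is a ramification divisor. If $E$ is polar, then $a$ is an immersion at its general point, so some $\partial y_l/\partial t$ is nonzero there. Both conclusions pass to a general linear combination of the $y_l$.
\end{proof}

\section{The spaces of iterated derivatives}\label{sec: derivatives}

We keep the notation of \S\ref{ssec: frames} and put $g_i:=\langle a^*\omega,\partial_i\rangle$. Let $V$ be the space of rational sections of $\cV$, on which the $\partial_i$ act through the connection. Since $\omega$ is closed, the operators
$$\nabla_i:=\partial_i-\tau g_i\qquad(i=1,\dots,n)$$
on $V[\tau]$ commute with each other and with $\tau$.

\begin{defn}
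For $j\ge0$, let $N_j\subset V[\tau]$ be the space of those elements which, in a Zariski neighbourhood of every point of $X$, can be written as
$$\sum_{|\alpha|+s\le j}\tau^s\nabla^\alpha h_{\alpha,s}$$
with $h_{\alpha,s}$ regular sections of $\cV$.
\end{defn}

Elements of $N_j$ have degree $\le j$ in $\tau$. The operators $\tau$ and $\nabla_i$ map $N_j$ to $N_{j+1}$.

\subsection{The lower bound}

\begin{prop}\label{prop: lower}
Set $e=e_a(X,\V)$. Then $e\ge0$, and for very general $\omega$ there is an integer $j_0$ such that
$$\dim N_j\ge e\binom{j-j_0+n+1}{n+1}\quad\text{for all } j\ge j_0.$$
\end{prop}

\begin{proof}
We refer to \cite{HTT} for the standard facts on $\cD$-modules. Choose an affine open set $\iota\colon U\hookrightarrow A$ such that $a(X)\cap U$ is smooth and nonempty, and $X_U=a^{-1}(U)$ is finite \'etale over it and disjoint from $B$. Let $\delta_1,\dots,\delta_q$ be the invariant vector fields dual to the $\theta_l$. Since $a(X_U)$ is locally a graph over $\C^n$, the direct image of $\cV_{|X_U}$ is the $\cD_U$-module
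$$\cM_U=a_*(\cV_{|X_U})[\eta_{n+1},\dots,\eta_q],$$
with action
\begin{equation}\label{eq: action}
\delta_l=\eta_l\quad(l>n),\qquad
\delta_i=\partial_i-\sum_{l>n}\eta_l\langle a^*\theta_l,\partial_i\rangle\quad(i\le n).
\end{equation}
Let $\cM\subseteq\iota_*\cM_U$ be its minimal extension. As $\nu$ is finite, $\cM$ corresponds to $\nu_*\IC(\V)$ under the Riemann--Hilbert correspondence.
\smallskip

\noindent\underline{Step 1}: $H^0(A,\cM)$ contains $e$ elements that are linearly independent over $S=\C[\delta_1,\dots,\delta_q]$.

Choose a good filtration $F$. Then $\gr\cM$ is a coherent sheaf on $T^*A=A\times\operatorname{Spec}S$ with $q$-dimensional support, and the $H^i(A,\gr\cM)$ are finitely generated graded $S$-modules. The support is finite over a dense open subset of $\operatorname{Spec}S$. So these modules are torsion for $i>0$, and the rank of $H^0(A,\gr\cM)$ is the degree of the characteristic cycle over $\operatorname{Spec}S$. By the index formula of Franecki and Kapranov \cite{FK}, this degree equals the Euler characteristic $e$. In particular $e\ge0$.

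Summing over the graded pieces, we find $h^i(F_j\cM)=O(j^{q-1})$ for $i>0$ and $\chi(F_j\cM)=e\,j^q/q!+O(j^{q-1})$. Therefore $h^0(F_j\cM)=e\,j^q/q!+O(j^{q-1})$, and the submodule $\gr H^0(A,\cM)$ of $H^0(A,\gr\cM)$ also has rank $e$. Lifting $e$ independent homogeneous elements gives the required sections $m_1,\dots,m_e$.
\smallskip

\noindent\underline{Step 2}: local form of the sections.

The $\cD_A$-submodule of $\iota_*\cM_U$ generated by $a_*\cV$ is $\cM'=\sum_\beta\delta^\beta(a_*\cV)$, and it equals $\cM_U$ on $U$. The minimal extension has no nonzero quotient supported outside $U$, so $\cM\subseteq\cM'$. Hence there is $j_0$ such that, on each member of a finite open cover of $A$, every $m_k$ is a sum of terms $\delta^\beta h$ with $|\beta|\le j_0$ and $h$ a section of $a_*\cV$.
\smallskip

\noindent\underline{Step 3}: specialization.

The countably many elements $\delta_1^{\alpha_1}\cdots\delta_n^{\alpha_n}m_k$ of $V\otimes_\C\C[\eta]$ are linearly independent over $\C[\eta]$. So for very general $c=(c_l)$ their values at $\eta=c$ are independent over $\C$. Consequently their images under $\eta\mapsto\tau c$ are independent over $\C[\tau]$. By \eqref{eq: action}, this substitution turns $\delta_i$ into $\nabla_i$ for $i\le n$. If $f_k$ is the image of $m_k$, then $f_k\in N_{j_0}$ by Step 2. Thus the $\tau^s\nabla^\alpha f_k$ with $|\alpha|+s\le j-j_0$ are linearly independent elements of $N_j$.
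\end{proof}

From now on $\omega$ is very general.

\subsection{Poles of the leading coefficients}

\begin{defn}
Let $E$ be a prime divisor. The \emph{type} along $E$ of a nonzero $f\in V[\tau]$ is the pair $(i,k)$, where $i=\deg_\tau f$ and $k$ is the order of pole along $E$ of the coefficient of $\tau^i$. We denote by $\Sigma_E(j)$ the set of types $(i,k)$ with $k\ge1$ of elements of $N_j$.

We put $\lambda_E:=1+1/r_E$ if $E$ is a ramification divisor not contained in $D$, and $\lambda_E:=1$ otherwise.
\end{defn}

Outside $B$ the operators $\nabla_i$ are regular, so $\Sigma_E(j)$ is empty unless $E\subseteq B$. The following estimate is the core of the paper.

\begin{prop}\label{prop: local}
Let $E$ be a component of $B$. There is a constant $c\ge0$ such that, for all integers $0\le l\le j$,
$$\#\{(i,k)\in\Sigma_E(j)\mid k>\lambda_Eb_E\,l+c\}\le \tfrac12\,b_E\,(j-l)(j-l+3).$$
\end{prop}

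\begin{proof}
Write $b=b_E$.
\smallskip

\noindent\underline{Case 1}: $E$ is contracted or contained in $D$.

If $E\subseteq D$, then $b=r_E+1$; otherwise $E$ is contracted and $b=r_E$. In both cases $t^b\partial_i$ is regular and tangent to $E$ at its generic point, by Lemma \ref{lem: fields}. So $\partial_i$ raises the order of pole by at most $b$. The $g_i$ have no pole along $E$, by Lemma \ref{lem: frame} (i). By induction on $j$, if $h$ is regular and $|\alpha|+s\le j$, then the coefficient of $\tau^i$ in $\tau^s\nabla^\alpha h$ has a pole of order at most $b(j-i)$. So there are at most $\frac12b(j-l)(j-l+1)$ types with $k>bl$.
\smallskip

\noindent\underline{Case 2}: $E$ is neither contracted nor contained in $D$.

We use the coordinates \eqref{eq: normal form} and trivialize $\cV$ by a horizontal frame. The type of a vector is the type of one of its entries, so it is enough to treat scalar functions.

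Let $\kappa$ be the field of fractions of $\C\{u\}$ and let $O=\kappa[[t]]$; this ring contains the local ring of $X$ along $E$. Denote by $O[\tau]_s$ the polynomials of degree $\le s$. Consider the $\kappa$-linear operator
$$\nabla:=\partial_w-\tau y',\qquad \partial_w=\tfrac1m t^{-b}\partial_t,\quad y'=\partial_wy\in t^{-b}O,$$
on $\kappa((t))[\tau]$. For $0\le l\le j$ set
$$P_j^l:=\sum_{s=0}^l\nabla^s\,O[\tau]_{j-s}.$$
The rule $\xi\mapsto\xi-\tau\,\xi(y)$ extends from vector fields to an action of the holomorphic differential operators in $(u,w)$, and $\nabla_i$ is the action of a vector field. An operator of order $\le p$ is a sum of terms $\partial_w^s\partial_u^\beta\circ\phi$ with $s+|\beta|\le p$ and $\phi\in\C\{u,w\}$. Since $\partial_u^\beta\circ\phi$ maps $O$ into $O[\tau]_{|\beta|}$, we obtain $N_j\subseteq P^j_j$.

The operator $\nabla$ maps $O[\tau]_{j-s}$ into $t^{-b}O[\tau]_{j-s+1}$. Hence the $h\in O[\tau]_{j-s}$ with $\nabla h\in O[\tau]$ form a subspace of codimension at most $b(j-s+2)$. For such $h$ one has $\nabla^sh\in P_j^{s-1}$. Therefore
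\begin{equation}\label{eq: steps}
\dim_\kappa P_j^s/P_j^{s-1}\le b\,(j-s+2)\qquad(1\le s\le j).
\end{equation}

\noindent\emph{Claim.} There is $c$, independent of $j$ and $l$, such that every element of $P^l_j$ has type $(i,k)$ with $k\le\lambda_Ebl+c$.
\smallskip

The Claim implies the proposition. Indeed, choose one element of $P_j^j$ for each type in $\Sigma_E(j)$ with $k>\lambda_Ebl+c$. A nontrivial $\kappa$-linear combination of these elements has the lexicographically largest of the types involved, so it is not in $P_j^l$. By \eqref{eq: steps} their number is at most
$$\dim_\kappa P_j^j/P_j^l\le\tfrac12b(j-l)(j-l+3).$$

It remains to prove the Claim. If $E$ is a ramification divisor, then $\lambda_Eb=m$. Since $\nabla$ raises orders of poles by at most $m$, we can take $c=0$.

Assume that $E$ is not a ramification divisor. Fix $i\le j$, and let $L\supseteq O$ be the space of coefficients of $\tau^i$ of the elements of $P^l_j$ of degree $\le i$. For $0\le h\le J$ we have $\tau^hP^l_j\subseteq P^l_{j+J}$. Filtering $P^l_{j+J}/P^0_{j+J}$ by the degree in $\tau$ and using \eqref{eq: steps}, we get
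$$(J+1)\dim_\kappa L/O\le\dim_\kappa P^l_{j+J}/P^0_{j+J}\le bl\,(j+J+1).$$
Letting $J\to\infty$ gives
\begin{equation}\label{eq: length}
\dim_\kappa L/O\le bl.
\end{equation}

Next we show that $L$ is a module over $O':=\kappa[[w]][y]$. The space $P^l_j$ is stable under $\kappa[[w]]$, because $[\nabla,\phi]=\partial_w\phi$. It is also stable under $y-\partial/\partial\tau$, because this operator commutes with $\nabla$ and preserves every $O[\tau]_s$. On leading coefficients $y-\partial/\partial\tau$ acts as multiplication by $y$, as required.

By Lemma \ref{lem: y} and Galois theory, $y$ generates $\kappa((t))$ over $\kappa((w))$. So $O'$ has finite colength in $O$, and it contains $t^cO$ for some $c$. If an element of $L$ has a pole of order $k$, then $L\supseteq t^{c-k}O$. By \eqref{eq: length} we conclude that $k-c\le bl$.
\end{proof}

\section{Topological Severi inequalities}\label{sec: main}

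For a prime divisor $E$ we write $v_E:=\vol_{X|E}(K_X+D)$ if $K_X+D$ is big, and $v_E:=0$ otherwise. We can now state the main result.

\begin{thm}[Topological Severi inequality]\label{thm: main}
Under Hypotheses \ref{hyp} one has
$$0\le \frac{e_a(X,\V)}{\rho}\le\vol(K_X+D)+\sum_E\Big(\big(1+\tfrac1{r_E}\big)^{n-1}-1\Big)\,r_E\,v_E,$$
where $E$ runs over the ramification divisors of $a$ not contained in $D$.
\end{thm}

We record the consequences before giving the proof.

\begin{cor}\label{cor: severi}
Under Hypotheses \ref{hyp}:
\begin{enumerate}[(i)]
\item $e_a(X,\V)\le2^{n-1}\rho\,\vol(K_X+D)$;
\item if every ramification divisor is contained in $D$, for instance if $a$ is birational onto its image, then $e_a(X,\V)\le\rho\,\vol(K_X+D)$.
\end{enumerate}
In particular \eqref{eq: general} and \eqref{eq: birational} hold. If $a$ is finite, they read $(-1)^nc_n(X)\le2^{n-1}K_X^n$ and $(-1)^nc_n(X)\le K_X^n$.
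\end{cor}

\begin{proof}
For the divisors in the sum we have $r_E=b_E\ge1$, so $\sum r_Ev_E\le\vol(K_X+D)$ by \eqref{eq: euler}. This gives (i), and (ii) is immediate. If $a$ is finite, then $Y=X$, and $K_X$ is nef because $X$ contains no rational curve.
\end{proof}

\begin{cor}\label{cor: perverse}
Let $\mathcal P$ be a simple perverse sheaf on an abelian variety $A$. Write it as the intermediate extension of a local system of rank $\rho$ on a smooth locally closed subvariety $U$, and assume $\dim U>0$. If $(X,D)$ is a smooth projective compactification of $U$ with simple normal crossing boundary, then
$$\chi(A,\mathcal P)\le\rho\,\vol(K_X+D).$$
\end{cor}

\begin{proof}
The inclusion of $U$ extends to a morphism $X\to A$ that is birational onto its image, and $\mathcal P=\nu_*\IC(\V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
For $0\le i\le j$ let $W_{j,i}\subset V$ be the space of coefficients of $\tau^i$ of the elements of $N_j$ of degree $\le i$. Then $\dim N_j=\sum_i\dim W_{j,i}$.

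Taking $l=j$ in Proposition \ref{prop: local}, we see that $W_{j,i}\subseteq H^0(\cV((2j+c)B))$ for a fixed integer $c$. If $B$ is not big, this gives $\dim N_j=o(j^{n+1})$, and $e_a(X,\V)=0$ by Proposition \ref{prop: lower}. So we may assume that $B$ is big. By \eqref{eq: euler}, we have to prove that
\begin{equation}\label{eq: goal}
e_a(X,\V)\le\rho\sum_{E\subseteq B}\lambda_E^{n-1}b_Ev_E.
\end{equation}

List the pairs $(E,k)$, with $E\subseteq B$ and $k\ge1$, in such a way that $k/b_E$ is non-decreasing. Adding the divisor $E$ at the step $(E,k)$ produces a chain $0=B_0<B_1<\cdots$. If $(E,k)$ is the $p$-th pair, then $B_p\le\lfloor\frac k{b_E}B\rfloor$, and both divisors have coefficient $k$ along $E$. Put
$$d_{E,j}(i,k):=\dim\frac{W_{j,i}\cap H^0(\cV(B_p))}{W_{j,i}\cap H^0(\cV(B_{p-1}))},\qquad
S_E(j):=\sum_{i,k}d_{E,j}(i,k).$$
Then
\begin{equation}\label{eq: count}
\dim N_j\le(j+1)\,h^0(\cV)+\sum_{E\subseteq B}S_E(j).
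\end{equation}
The number $d_{E,j}(i,k)$ vanishes unless $(i,k)\in\Sigma_E(j)$. By Lemma \ref{lem: restricted} it satisfies, uniformly in $i$ and $j$,
\begin{equation}\label{eq: piece}
d_{E,j}(i,k)\le h_E(k/b_E)\le\frac{\rho\,v_E}{(n-1)!}\Big(\frac k{b_E}\Big)^{n-1}+o(k^{n-1}).
\end{equation}

For real $x\ge0$ let $T(x)$ be the number of $(i,k)\in\Sigma_E(j)$ with $k>\lambda_Eb_Ex$. By Proposition \ref{prop: local}, $T(x)=0$ for $x\ge j+c$, and
$$T(x)\le\tfrac12b_E(j-x)^2+O(j)\quad\text{uniformly for } 0\le x\le j+c.$$
So for $n\ge2$ we have
\begin{align*}
\sum_{(i,k)\in\Sigma_E(j)}\Big(\frac k{b_E}\Big)^{n-1}
&=\lambda_E^{n-1}\int_0^{j+c}(n-1)x^{n-2}\,T(x)\,dx\\
&\le\lambda_E^{n-1}b_E\,\frac{j^{n+1}}{n(n+1)}+O(j^n).
\end{align*}
For $n=1$ the sum is $T(0)$ and the same bound holds. Together with \eqref{eq: piece} this gives
\begin{equation}\label{eq: SE}
S_E(j)\le\rho\,\lambda_E^{n-1}b_Ev_E\,\frac{j^{n+1}}{(n+1)!}+o(j^{n+1}).
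\end{equation}
Comparing \eqref{eq: count} and \eqref{eq: SE} with Proposition \ref{prop: lower}, we obtain \eqref{eq: goal}.
\end{proof}

\begin{rem}\label{rem: equality}
If $B$ is big and \eqref{eq: goal} is an equality, the proof shows that \eqref{eq: SE} is an equality for every component $E$ of $B$.
\end{rem}

\section{The cases of equality}\label{sec: equality}

In this section $D=0$ and $\V=\C$. When $X$ is of general type we denote by $X_c$ its canonical model \cite{BCHM}. It has rational singularities, so $a$ induces a morphism $a_c\colon X_c\to A$.

\begin{thm}\label{thm: equality}
Assume that $X$ is of general type, that $n\ge2$ and that $a$ is strongly generating.
\begin{enumerate}[(i)]
\item Suppose that $a$ has no ramification divisor. Then $e_a(X)=\vol(K_X)$ if and only if $a_c$ is an isomorphism onto a smooth ample divisor.
\item One has $e_a(X)=2^{n-1}\vol(K_X)$ if and only if $a_c$ is a double cover of $A$ branched on a smooth ample divisor.
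\end{enumerate}
\end{thm}

The ``if'' parts are checked in Examples \ref{ex: divisors} and \ref{ex: cyclic}. For the converses we need two lemmas.

\begin{lem}\label{lem: free}
Let $L$ be a nef and big $\Q$-divisor on a smooth projective variety of dimension $d\ge1$. Suppose that $L\sim_\Q G+F$ with $G$ nef and $F\ge0$. If $G^d\ge L^d$, then $F=0$.
\end{lem}

\begin{proof}
We have $G^d\le LG^{d-1}\le\dots\le L^d$, so all these numbers are equal. By the equality case of the Khovanskii--Teissier inequalities \cite[Theorem D]{BFJ}, $G$ and $L$ are numerically proportional, hence numerically equivalent. So $F=0$.
\end{proof}

\begin{lem}\label{lem: purity}
Let $T$ be a normal variety of dimension $d$ and $\psi\colon T\to A$ a morphism. Let $x\in T$ be a point outside the divisor of some nonzero form $\psi^*\vartheta$, with $\vartheta\in H^0(A,\Omega^d_A)$. Then $T$ is smooth and $\psi$ is an immersion near $x$.
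\end{lem}

\begin{proof}
The sheaf $\omega_T$ is invertible at $x$ and is generated by pull-backs of $d$-forms. So there are local functions $z_1,\dots,z_d$ at $\psi(x)$ such that $\psi^*(dz_1\wedge\dots\wedge dz_d)$ is a generator. Near $x$, the map $z\circ\psi$ to $\mathbb A^d$ is \'etale in codimension one. Its source is normal and its target is smooth, so it is \'etale by purity of the ramification locus \cite[Tag 0EA4]{St}.
\end{proof}

After blowing up, we may assume that $\sigma\colon X\to X_c$ is a morphism. We denote by $P$ the pull-back of $K_{X_c}$ to $X$ or to any higher model. Then $v_E=P^{n-1}E$, which is positive exactly when $E$ is not $\sigma$-exceptional. In particular $v_E>0$ if $E$ is polar.

\begin{proof}[Proof of Theorem \ref{thm: equality} (i)]
Polar divisors exist. Otherwise $a(X)=A$ by Lemma \ref{lem: frame} (iv), the map $Y\to A$ is \'etale by purity, and $X$ is not of general type. Let $v>0$ be the sum of the $v_E$ over all polar divisors.
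\smallskip

\noindent\underline{Step 1}: if $E$ is polar, then $k\le i+1$ for all $(i,k)\in\Sigma_E(j)$.

We use the notation of Case 2 of Proposition \ref{prop: local}. Here $m=2$, and $y'O=t^{-1}O$ by Lemma \ref{lem: y}. For $h\in O$ we have $\tau y'h=\partial_wh-\nabla h$. So $\sum_s\nabla^s(t^{-1}O)$ is stable under $\tau$, and therefore contains $P^j_j$. An element $\sum_{s\le i}\nabla^sh_s$, with $h_s\in t^{-1}O$ and $h_i\ne0$, has degree $i$ and leading coefficient $(-y')^ih_i$. This proves the assertion.
\smallskip

\noindent\underline{Step 2}: $X_c$ is smooth and $\Omega^1_{X_c}$ is generated by $\theta_1,\dots,\theta_n,\omega$.

Fix $0<\epsilon<1$. By Step 1 and \eqref{eq: piece}, for polar $E$ the terms with $i\le(1-\epsilon)j$ contribute at most $v_E((1-\epsilon)j)^{n+1}/(n+1)!+o(j^{n+1})$ to $S_E(j)$. So Remark \ref{rem: equality} gives
\begin{equation}\label{eq: top}
\sum_{i>(1-\epsilon)j}\dim W_{j,i}\ge\big(1-(1-\epsilon)^{n+1}\big)\frac{v\,j^{n+1}}{(n+1)!}+o(j^{n+1}).
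\end{equation}
Let $X'\to X$ resolve the map $(1:g_1:\dots:g_n)$, and let $G$ be the pull-back of the hyperplane $\{z_0=0\}$. Then $G$ is nef and $g_i\in H^0(G)$. Choose an effective divisor $\Delta$ whose support contains $G$, and such that each $\partial_i$ maps $\OO(F)$ to $\OO(F+\Delta)$ for every $F$ supported on $\Delta$. The induction of Case 1 of Proposition \ref{prop: local} gives $W_{j,i}\subseteq H^0(iG+(j-i)\Delta)$. Hence the left-hand side of \eqref{eq: top} is at most $\epsilon\vol(G+\epsilon\Delta)j^{n+1}/n!+o(j^{n+1})$. Letting $j\to\infty$ and then $\epsilon\to0$, we find $G^n\ge v$.

On $X$ the $g_i$ have at most simple poles, and only along polar divisors. So $v\ge P^{n-1}G$, and the Khovanskii--Teissier inequality yields
$$G^n\ge P^{n-1}G\ge(P^n)^{\frac{n-1}n}(G^n)^{\frac1n}.$$
As $G^n>0$ and $n\ge2$, we get $G^n\ge P^n$.

The forms $\theta,g_1\theta,\dots,g_n\theta$ are, up to sign, the pull-backs of the $n$-fold products of $\theta_1,\dots,\theta_n,\omega$. Their divisors on $X_c$ pull back to $G_i+F$, where $F\ge0$ and the $G_i\in|G|$ have no common point. By Lemma \ref{lem: free} we have $F=0$, so the divisors on $X_c$ have no common point. Now apply Lemma \ref{lem: purity}.
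\smallskip

\noindent\underline{Step 3}: $q=n+1$ and $a_c$ is an embedding.

By Step 2 the normal bundle of the immersion $a_c$ is an extension of $\OO(K_{X_c})$ by $\OO^{\oplus(q-n-1)}$. It splits, since $H^1(-K_{X_c})=0$ by Kodaira vanishing. So $q-n-1$ independent $1$-forms of $A$ vanish on $X_c$, which forces $q=n+1$.

We conclude by a connectedness argument in the style of \cite{Deb}. The Gauss map of $a_c$ is finite because $K_{X_c}$ is ample. Hence the difference map $X_c\times X_c\to A$ is a submersion outside a set of dimension $n\le2n-2$. So the finite part of its Stein factorization is \'etale in codimension one, hence \'etale. It is then trivial, since $a$ is strongly generating. Thus $X_c\times_AX_c$ is connected. The diagonal is open and closed in it, so $a_c$ is an embedding. Its image is a divisor with ample normal bundle, hence an ample divisor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: equality} (ii)]
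By \eqref{eq: goal} and \eqref{eq: euler}, every component $E$ of $R$ with $v_E>0$ is a ramification divisor with $r_E=1$. In particular there are no polar divisors. So $a(X)=A$, $q=n$, $\omega=0$ and $\nabla_i=\partial_i$. The divisor $R_c$ of $\theta$ on $X_c$ is reduced and ample. The form $\theta$ is now unique up to scalars, so we are free to blow up $X$ further.
\smallskip

\noindent\underline{Step 1}: the Gauss map of a component of $R_c$.

Let $E\subset X$ be the strict transform of a component of $R_c$. Choose a rational function $t$ with $\ord_Et=1$ and put $\xi_i:=(t\,\partial_it)_{|E}$. Let $\vartheta_i$ be the contraction of $\theta$ with $\partial_i$; it is the pull-back of an invariant $(n-1)$-form. Since $dt\wedge\vartheta_i=(\partial_it)\theta$, the restrictions $\vartheta_{i|E}$ are the products of the $\xi_i$ with one fixed rational form. They are not all zero, as $E$ is not contracted.

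We may assume that the union of the supports of $R$ and $\dv(t)$ has simple normal crossings, and that $(\xi_1:\dots:\xi_n)$ is a morphism on $E$. Then $G_E:=-\min_i\dv(\xi_i)$ is nef. We claim that
\begin{equation}\label{eq: gauss}
G_E^{n-1}\ge2^{n-1}v_E.
\end{equation}

We first find an effective divisor $\Delta_E$ on $E$ with the following property: if $f\in W_{j,i}$ has a pole of order at most $k$ along $E$, with $k\le2j$, then
\begin{equation}\label{eq: symbol}
(t^kf)_{|E}\in H^0(E,\,jG_E+(2j-k)\Delta_E).
\end{equation}
Only finitely many prime divisors $\Gamma\subset E$ need attention: those contained in the support of $G_E$, or in another component of $R$ or of $\dv(t)$. At a general point of such a $\Gamma$ choose coordinates $t_0,s,\dots$ with $E=\{t_0=0\}$ and $\Gamma=\{t_0=s=0\}$. We can arrange that the $\partial_i$ are regular outside $t_0s=0$, and that $t$ is a unit times $t_0s^p$ for an integer $p$.

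Let $\beta=\min_i\ord_\Gamma(t_0\partial_it_0)_{|E}$, so that $\min_i\ord_\Gamma\xi_i=\beta+2p$. By Lemma \ref{lem: fields}, for some $M_0$ we can write
$$t_0^2\partial_i=(t_0\partial_it_0)_{|E}\;t_0\partial_{t_0}+t_0s^{-M_0}\zeta_i,$$
with $\zeta_i$ holomorphic and logarithmic along $t_0s=0$. Let $\mathrm{val}$ be the monomial valuation with $\mathrm{val}(t_0)=M$ and $\mathrm{val}(s)=1$, where $M$ is large. Then $\partial_i$ lowers $\mathrm{val}$ by at most $2M-\beta$, so $\mathrm{val}(f)\ge-j(2M-\beta)$. Therefore
$$\ord_\Gamma(t^kf)_{|E}\ge \mathrm{val}(f)+k(M+p)\ge j(\beta+2p)-(M+p)(2j-k).$$
This proves \eqref{eq: symbol}.

In the coordinates \eqref{eq: normal form} we have $m=2$, and the derivatives $\partial_w^sh$ of a power series $h$ contain no even negative power of the local parameter. So every $(i,k)\in\Sigma_E(j)$ has $k$ odd and $0<k<2(j-i)$. The sum of $k^{n-1}$ over all pairs with these two properties is asymptotic to $2^{n-1}j^{n+1}/(n(n+1))$. For fixed $0<\epsilon<1$, a positive proportion of them satisfy $k>2(1-\epsilon)j$. By \eqref{eq: piece} and Remark \ref{rem: equality}, for large $j$ one of the latter pairs has
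$$d_{E,j}(i,k)\ge(1-\epsilon)\,v_E\,k^{n-1}/(n-1)!.$$
By \eqref{eq: symbol} this gives $\vol_E(G_E+2\epsilon\Delta_E)\ge(1-\epsilon)^n2^{n-1}v_E$. Letting $\epsilon\to0$ we get \eqref{eq: gauss}.
\smallskip

\noindent\underline{Step 2}: $X_c$ and $R_c$ are smooth, and $R_c\to A$ is an immersion.

Let $T$ be the normalization of $\sigma(E)$. By adjunction \cite[\S4.1]{Ko} there is an effective $\Q$-divisor $\Diff$ with
$$K_T+\Diff\sim_\Q(K_{X_c}+R_c)_{|T}\sim_\Q 2K_{X_c|T}.$$
Let $K_i$ be the divisors on $T$ of the nonzero forms $\vartheta_{i|E}$. The $\Q$-Cartier divisors $K_i+\Diff$ pull back to $G_i+F$ on $E$, where $F\ge0$ and the $G_i\in|G_E|$ have no common point. By \eqref{eq: gauss} and Lemma \ref{lem: free}, applied to $L=2P_{|E}$, we have $F=0$. So $\Diff=0$ and the $K_i$ have no common point. By Lemma \ref{lem: purity}, $T$ is smooth and $T\to A$ is an immersion.

This holds for every component of $R_c$. By inversion of adjunction \cite[Theorem 4.9]{Ko}, the pair $(X_c,R_c)$ is plt near $R_c$. Hence $R_c$ is normal \cite[Proposition 5.51]{KM}, and so it is smooth. Moreover $\Diff=0$ implies that $X_c$ is smooth at the codimension one points of $R_c$.

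Let $x\in R_c$ and take the local index one cover of the divisor $R_c$, which has a single point over $x$. The preimage pair is plt \cite[Proposition 5.20]{KM}, so the preimage of $R_c$ is normal. It is \'etale in codimension one over the smooth variety $R_c$, hence \'etale. So the cover is trivial and $R_c$ is Cartier at $x$. It follows that $X_c$ is smooth along $R_c$. Outside $R_c$, the variety $X_c$ is smooth and $a_c$ is \'etale, by Lemma \ref{lem: purity}.
\smallskip

\noindent\underline{Step 3}: the involution.

By Step 2, at every point of $R_c$ the map $a_c$ has the form $(u,t)\mapsto(u,t^2)$. In particular $a_c$ is finite. Since $n\ge2$, the ample divisor $R_c$ is connected. Let $Z$ be the normalization of the component of $X_c\times_AX_c$ that contains the graphs of the local involutions $t\mapsto-t$.

The first projection $Z\to X_c$ is finite, and it is a local isomorphism along the diagonal copy of $R_c$. So this copy is open and closed in the preimage of $R_c$. That preimage is ample, hence connected. Therefore $Z\to X_c$ has degree one, and $Z$ is the graph of an involution of $X_c$ over $A$. The quotient is \'etale over $A$, hence equal to $A$ because $a$ is strongly generating. The branch divisor is smooth, and it is ample because it pulls back to $2R_c$.
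\end{proof}

\section{Examples}\label{sec: examples}

We first check that the inequalities are sharp, and then look at two cases where they are strict.

\begin{ex}[Smooth divisors]\label{ex: divisors}
Let $X\subset A$ be a smooth ample divisor of dimension $n$. Then $c(\Omega^1_X)=(1-K_X)^{-1}$, so
$$e_a(X)=K_X^n=(n+1)!\,\chi(\omega_X).$$
\end{ex}

\begin{ex}[Simple cyclic covers]\label{ex: cyclic}
Let $\dim A=n$, let $L$ be ample, and let $X\to A$ be the simple cyclic cover of degree $k\ge2$ branched on a smooth divisor $D_0\in|kL|$. Then $\chi_{\rm top}(X)=-(k-1)\chi_{\rm top}(D_0)$. Hence
$$e_a(X)=(k-1)k^nL^n,\qquad K_X^n=k(k-1)^nL^n.$$
The ratio is $(1+\frac1{k-1})^{n-1}$ and $r_E=k-1$, so Theorem \ref{thm: main} is an equality for every $k$. Each nontrivial character of the Galois group defines a rank one local system on $A\setminus D_0$ whose intermediate extension has Euler characteristic $D_0^n=\vol(K_A+D_0)$. So Corollary \ref{cor: perverse} is sharp also with nontrivial monodromy.
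\end{ex}

\begin{ex}[Cuspidal divisors]
Let $\dim A=n+1$, let $L$ be very ample, and let $h_2\in H^0(2L)$ and $h_3\in H^0(3L)$ be general. The divisor $h_3^2=h_2^3$ has a cuspidal edge. Its normalization $X$ is the smooth subvariety $\{z^2=h_2,\ z^3=h_3\}$ of the total space of $L$. From $c(\Omega^1_X)=(1-L)(1-2L)^{-1}(1-3L)^{-1}$ we get
$$e_a(X)=6\,(2\cdot3^n-2^n)L^{n+1},\qquad K_X^n=6\cdot4^nL^{n+1}.$$
These numbers agree only for $n=1$, in accordance with Theorem \ref{thm: equality}.
\end{ex}

\begin{ex}[No reverse inequality]
Let $C_1,C_2,C_3$ be ramified double covers of elliptic curves, and let $X$ resolve the quotient $Y$ of $C_1\times C_2\times C_3$ by the diagonal involution. This is the threefold of general type of Ein and Lazarsfeld \cite{EL}. The involution has $-\prod\chi_{\rm top}(C_i)$ fixed points, so $\chi_{\rm top}(Y)=0$. As $Y$ is a rational homology manifold, $e_a(X)=0$.
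\end{ex}

\begin{qst}
Suppose that $X$ is of general type and that its Albanese map is generically finite and not composed with an involution. Does one have $e_a(X)\le(3/2)^{n-1}\vol(K_X)$? Cyclic triple covers would attain this bound.
\end{qst}

\begin{qst}
For a general unitary twist, $e_a(X)$ is a sum of $n+1$ Hodge numbers, the first of which is $\chi(\omega_X)$. For a smooth ample divisor they are the Eulerian numbers multiplied by $\vol(K_X)/(n+1)!$. Are these values upper bounds whenever $a$ is birational onto its image? The first of these bounds is \eqref{eq: question}, and their sum is \eqref{eq: birational}.
\end{qst}

\end{document}
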